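\documentclass{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathcal{I}}

\begin{document}
\title{Rosenthal bases and Banach spaces with a unique spreading model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For each $1<p\leqslant\infty$, we construct a reflexive Banach space $X_p$ with a $1$-symmetric basis such that every normalized, weakly null sequence in $X_p$ has a subsequence which is equivalent to the basis and spans a complemented subspace. The space $X_p$ contains no copy of $c_0$ or of any $\ell_q$, and it is superreflexive when $p<\infty$. This gives negative answers to Rosenthal's question on a subsequence characterization of the bases of $c_0$ and $\ell_q$, and to Argyros's question on spaces with a unique spreading model. We deduce that $X_p$ is complementably minimal and that the compact operators form the only non-trivial closed ideal of operators on $X_p$. The fundamental function of $X_p$ is $n^{1/p+o(1)}$, and the omitted exponent $p=1$ cannot occur.
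\end{abstract}

\section{Introduction}

A number of Banach space properties prescribe a single model which must appear inside every normalized, weakly null sequence. Causey and Navoyan \cite{CN} introduced the $\xi$-Schur spaces, $0<\xi<\omega_1$, and characterized them as the spaces in which every such sequence has a subsequence behaving like the $\ell_1$ basis on the sets of the Schreier family $\mathcal{S}_\xi$. The hereditary Dunford--Pettis property asks for a subsequence equivalent to the $c_0$ basis \cite{Cem}, and in $\ell_q$ one finds the $\ell_q$ basis. In each of these examples the model is classical. This paper concerns the question of whether it has to be.

Let $U=(u_i)_{i=1}^\infty$ be a normalized, subsymmetric basic sequence, let $1\leqslant\xi\leqslant\omega_1$, and let $\mathcal{S}_{\omega_1}$ consist of all finite subsets of $\nn$. Call a Banach space $(\xi,U)$-\emph{homogeneous} if every normalized, weakly null sequence in it has a subsequence $(x_i)_{i=1}^\infty$ such that, for some constant $C$ depending on the sequence,
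$$C^{-1}\Bigl\|\sum_{i\in F}a_iu_i\Bigr\|\leqslant\Bigl\|\sum_{i\in F}a_ix_i\Bigr\|\leqslant C\Bigl\|\sum_{i\in F}a_iu_i\Bigr\|$$
for all $F\in\mathcal{S}_\xi$ and all scalars $(a_i)_{i\in F}$. When $U$ is the $\ell_1$ basis, this is the $\xi$-Schur property.

There is a well known problem at each end of this hierarchy. At $\xi=1$, Argyros asked whether a space all of whose spreading models are equivalent must have the basis of $c_0$ or some $\ell_q$ as that spreading model (see \cite{AOST}, \cite{FPR}). At $\xi=\omega_1$, call a normalized basis a \emph{Rosenthal basis} if each of its normalized block sequences has a subsequence equivalent to the basis. Rosenthal asked whether such a basis must be equivalent to that of $c_0$ or some $\ell_q$ (see \cite{FPR}). Without the passage to a subsequence, this is Zippin's theorem on perfectly homogeneous bases \cite{Z}. Ferenczi, Pelczar, and Rosendal \cite{FPR} gave a positive answer when the equivalence constants are uniform, and under several other additional hypotheses. To our knowledge, both problems have remained open.

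Our main theorem answers Rosenthal's question in the negative.

\begin{theorem}\label{main}
For each $1<p\leqslant\infty$, there exists a reflexive Banach space $X_p$ with a normalized, $1$-symmetric basis $(e_i)_{i=1}^\infty$ having the following properties.
\begin{enumerate}[(i)]
\item Every normalized block sequence, and every normalized, weakly null sequence in $X_p$, has a subsequence which is equivalent to $(e_i)_{i=1}^\infty$ and whose closed span is complemented in $X_p$.
\item $\|\sum_{i=1}^n e_i\|=n^{1/p}\lambda(n)$, where $\lambda(n)\to\infty$ and $\log\lambda(n)/\log n\to0$.
\item $X_p$ contains no isomorphic copy of $c_0$ or of $\ell_q$, $1\leqslant q<\infty$.
\item If $p<\infty$, then $X_p$ is superreflexive.
\end{enumerate}
\end{theorem}

The same spaces settle the question of Argyros, together with its analogue at every level of the hierarchy.

\begin{theorem}\label{spreading}
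Let $1<p\leqslant\infty$ and let $U$ be the basis of $X_p$. Then $X_p$ is $(\xi,U)$-homogeneous for all $1\leqslant\xi\leqslant\omega_1$. Every spreading model generated by a normalized basic sequence in $X_p$ is equivalent to $U$, and none is equivalent to the basis of $c_0$ or $\ell_q$.
\end{theorem}

Gohberg, Markus, and Feldman \cite{GMF} proved that the compact operators form the only non-trivial closed ideal of operators on $c_0$ or $\ell_q$. The Argyros--Haydon space \cite{AH} also has this property, but we know of no earlier non-classical example with an unconditional basis. The spaces $X_p$ provide continuum many.

\begin{theorem}\label{ideals}
Fix $1<p\leqslant\infty$.
\begin{enumerate}[(i)]
\item The identity of $X_p$ factors through every non-compact operator on $X_p$. The compact operators form the only non-zero, proper, closed, two-sided ideal of $\mathfrak{L}(X_p)$.
\item Every closed, infinite dimensional subspace of $X_p$ contains a copy of $X_p$ which is complemented in $X_p$.
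\item For distinct values of $p$, the spaces $X_p$ are totally incomparable.
\end{enumerate}
\end{theorem}

We mention the closest earlier examples. Altshuler \cite{Alt} constructed a space with a symmetric basis which contains no $c_0$ or $\ell_q$ and in which all symmetric basic sequences are equivalent. That condition concerns only sequences which are already symmetric. Schlumprecht's space is complementably minimal \cite{AS}, but it admits an $\ell_1$ spreading model \cite{KL}, so its basis is not a Rosenthal basis. Argyros and Motakis \cite{AM2} showed that a space with a unique spreading model need not contain an asymptotic $\ell_q$ subspace; in their example the spreading model is classical.

Our norms are defined implicitly, in the manner of Figiel and Johnson \cite{FJ}. The requirement that each piece of a vector be measured by a norm depending on the size of the preceding pieces comes from the method of saturation under constraints of Odell and Schlumprecht \cite{OS}, developed further by Argyros and Motakis \cite{AM1}. We pass from $p=\infty$ to finite $p$ by a Calder\'on--Lozanovskii product, much as Schlumprecht's space was interpolated in \cite{CKKM}.

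The construction produces a decreasing sequence of norms $M_l$ on $c_{00}$, where $M_l$ is $l^2$-convex. Theorem \ref{main} rests on three facts about them. First, the basis dominates every normalized, disjointly supported sequence. Second, such a sequence $(x_j)_{j=1}^\infty$ dominates the basis if $M_{l_j}(x_j)$ is bounded away from zero, where $l_j$ exceeds the total size of the preceding supports. Third, a normalized sequence cannot be asymptotically small in $M_l$ for all large $l$. One can force the second fact by closing the norm under a suitable operation, but unlimited iteration of that operation puts the third fact at risk. The new device is to permit only $k$ iterations at level $k$, and to arrange that level $k+1$ absorbs one more iteration at bounded cost.

The final section shows that the range of $p$ in Theorem \ref{main} is optimal.

\section{Symmetric norms}

We use real scalars. Absolute values, products, powers, and inequalities in $c_{00}$ are coordinatewise. For $I\subset\nn$ and $x\in c_{00}$, $Ix$ is the restriction of $x$ to $I$. We write $\one_n=\sum_{i=1}^ne_i$, and $c_{00}^n$ denotes the set of vectors with at most $n$ non-zero coordinates. Vectors are \emph{disjoint} if their supports are pairwise disjoint.

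A \emph{symmetric norm} is a norm $\nu$ on $c_{00}$ which is invariant under permutations, has $\nu(e_1)=1$, and satisfies $\nu(x)\leqslant\nu(y)$ whenever $|x|\leqslant|y|$. Any such norm lies between $\|\cdot\|_\infty$ and $\|\cdot\|_1$. For $1\leqslant q<\infty$, we say $\nu$ is $q$-\emph{convex} if
$$\nu\bigl((|x|^q+|y|^q)^{1/q}\bigr)\leqslant\bigl(\nu(x)^q+\nu(y)^q\bigr)^{1/q}\qquad(x,y\in c_{00}).$$
Thus convexity constants are always equal to $1$. The next facts are standard. The first is \cite[Proposition 1.d.5]{LT2}, and the last follows by averaging over permutations.

\begin{fact}\label{fact}
Let $\nu$ be a symmetric norm.
\begin{enumerate}[(i)]
\item If $\nu$ is $q$-convex, then it is $q'$-convex for all $1\leqslant q'\leqslant q$.
\item A supremum of $q$-convex symmetric norms is a $q$-convex symmetric norm.
\item If $\nu$ is $q$-convex and $x_1,\ldots,x_m$ are disjoint, then $\nu(\sum_i x_i)\leqslant m^{1/q}\max_i\nu(x_i)$. In particular, $\nu\leqslant n^{1/q}\|\cdot\|_\infty$ on $c_{00}^n$.
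\item $\nu(x)\geqslant n^{-1}\nu(\one_n)\sum_{i=1}^n|x(i)|$ for all $x\in c_{00}$ and $n\in\nn$.
\end{enumerate}
\end{fact}

Fix an integer $k_0\geqslant2$ so large that for all $k\geqslant k_0$,
\begin{equation}\label{large}
\exp\Bigl(\frac{k^{5/2}}{2(k+1)^2}\Bigr)\geqslant1+\frac{k^{5/2}}{2}\qquad\text{and}\qquad(k+1)\log\bigl((k+1)^4+1\bigr)\leqslant k^{3/2}.
\end{equation}
Through the end of Section \ref{spaces}, the letters $k,l,r$ denote integers which are at least $k_0$. For $t\geqslant1$, let
$$g_k(t)=\min\{1+\log t,\ t^{1/k^2}\}.$$
Define
$$E_k(x)=\sup_\mu\Bigl(\sum_{i\in\supp(\mu)}\mu(i)\,\bigl|g_k(1/\mu(i))\,x(i)\bigr|^{k^2}\Bigr)^{1/k^2},$$
where $\mu$ ranges over the non-negative members of $c_{00}$ with $\|\mu\|_1\leqslant1$. This is a supremum of weighted $\ell_{k^2}$ seminorms. All weights are at most $1$, and a point mass gives weight $1$. Hence $E_k$ is a $k^2$-convex symmetric norm.

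\begin{lemma}\label{base}
\begin{enumerate}[(i)]
\item If $x_1,\ldots,x_m$ are disjoint and $a=\sum_{i=1}^m a_ie_i$, then $$E_k\Bigl(\sum_{i=1}^m a_ix_i\Bigr)\leqslant E_k(a)\max_iE_k(x_i).$$
\item $E_k\leqslant e^{1/\sqrt k}E_{k+1}$.
\item For each $l$ there exists $C_l<\infty$ such that $E_k\leqslant E_l+C_l\|\cdot\|_\infty$ for all $k\leqslant l$.
\item $E_k(\one_n)\geqslant g_k(n)$ for all $n\in\nn$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ The function $L\mapsto\log g_k(e^L)$ is concave on $[0,\infty)$ and vanishes at $0$, so it is subadditive. Therefore $\psi(t)=t\,g_k(1/t)^{k^2}$ is submultiplicative on $(0,1]$. Set $\psi(0)=0$ and $x=\sum_i a_ix_i$. Given $\mu$, let $\bar\mu(i)=\sum_{j\in\supp(x_i)}\mu(j)$. Then $\|\bar\mu\|_1\leqslant1$ and
\begin{align*}
\sum_j\psi(\mu(j))|x(j)|^{k^2}&\leqslant\sum_{i:\bar\mu(i)>0}\psi(\bar\mu(i))|a_i|^{k^2}\sum_{j\in\supp(x_i)}\psi\Bigl(\frac{\mu(j)}{\bar\mu(i)}\Bigr)|x_i(j)|^{k^2}\\
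&\leqslant E_k(a)^{k^2}\max_iE_k(x_i)^{k^2}.
\end{align*}

$(ii)$ Since $\mu$ has mass at most $1$, the $L_q(\mu)$ norm increases with $q$. It is therefore enough to check that $g_k(e^L)\leqslant e^{1/\sqrt k}g_{k+1}(e^L)$ for $L\geqslant0$. If $L\leqslant k^{5/2}/2$, this follows from
$$\frac{L}{k^2}-\frac{L}{(k+1)^2}\leqslant\frac{2L}{k^3}\leqslant\frac1{\sqrt k}.$$
If $L\geqslant k^{5/2}/2$, then $e^{L/(k+1)^2}\geqslant1+L$ by \eqref{large} and convexity, so $g_{k+1}(e^L)=1+L\geqslant g_k(e^L)$.

$(iii)$ Let $C_l=\sup_{t\geqslant1}(1+\log t-t^{1/l^2})$. Then $0\leqslant C_l<\infty$ and $g_k\leqslant g_l+C_l$. Now use the monotonicity of the $L_q(\mu)$ norms and the triangle inequality in $L_{l^2}(\mu)$.

$(iv)$ Take $\mu=n^{-1}\one_n$.
\end{proof}

\section{An implicitly defined scale of norms}

A \emph{scale} is a sequence $(M_l)_{l\geqslant k_0}$ of symmetric norms such that $M_l\geqslant M_{l+1}$ and $M_l$ is $l^2$-convex for every $l$. A \emph{system} is a finite sequence $\ii=(I_1,\ldots,I_m)$ of non-empty, pairwise disjoint, finite subsets of $\nn$. Given a scale, a system $\ii$, and $r\geqslant k_0$, let
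\begin{equation}\label{step}
l_j=r+\sum_{i<j}|I_i|\qquad\text{and}\qquad T_{r,\ii}x=\sum_{j=1}^mM_{l_j}(I_jx)e_j.
\end{equation}
For a symmetric norm $\nu$, define
$$(\Gamma_r\nu)(x)=\sup\{\nu(T_{r,\ii}x):\ii\text{ is a system}\}.$$
We regard $\Gamma_r$ as an operation on norms. Its $d$-fold iterate is $\Gamma_r^d$, and $\Gamma_r^0\nu=\nu$.

\begin{lemma}\label{gamma}
Fix a scale and a symmetric norm $\nu$.
\begin{enumerate}[(i)]
\item $\Gamma_r\nu$ is a symmetric norm, $\Gamma_r\nu\geqslant\max\{\nu,M_r\}$, and $\Gamma_{r'}\nu\leqslant\Gamma_r\nu$ for $r'\geqslant r$.
\item If $\nu$ is $q$-convex and $q\leqslant r^2$, then $\Gamma_r\nu$ is $q$-convex.
\item If $\nu_\alpha$ are symmetric norms, $c_\alpha>0$, and $\nu\leqslant\sup_\alpha c_\alpha\nu_\alpha$ on $c_{00}^n$, then $\Gamma_r\nu\leqslant\sup_\alpha c_\alpha\Gamma_r\nu_\alpha$ on $c_{00}^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
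$(i)$ Each coordinate of $T_{r,\ii}x$ is a seminorm in $x$ which increases with $|x|$, and $\|T_{r,\ii}x\|_1\leqslant\|x\|_1$. So $\Gamma_r\nu$ is a seminorm which increases with $|x|$ and is dominated by $\|\cdot\|_1$. It is clearly invariant under permutations. Systems of singletons give $\Gamma_r\nu\geqslant\nu$, and systems with one set give $\Gamma_r\nu\geqslant M_r$. The last inequality holds because the scale decreases.

$(ii)$ Write $T=T_{r,\ii}$. Each $M_{l_j}$ is $q$-convex, so $T((|x|^q+|y|^q)^{1/q})\leqslant((Tx)^q+(Ty)^q)^{1/q}$. Apply $\nu$ and take the supremum over $\ii$.

$(iii)$ The sets in a system are disjoint, so $T_{r,\ii}$ maps $c_{00}^n$ into itself.
\end{proof}

\begin{proposition}\label{exists}
There exists a scale $(M_l)_{l\geqslant k_0}$ whose associated operations $\Gamma_r$ satisfy
\begin{equation}\label{implicit}
M_l=\sup_{k\geqslant l}N_k,\qquad\text{where}\qquad N_k=\Gamma_{k^4}^{\,k}E_k.
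\end{equation}
\end{proposition}

\begin{proof}
Let $M_l^{(0)}=\|\cdot\|_\infty$ for all $l$. Given the scale $(M_l^{(n)})_l$, with maps $T^{(n)}_{r,\ii}$ and operations $\Gamma_r^{(n)}$, let
$$M_l^{(n+1)}=\sup_{k\geqslant l}\bigl(\Gamma^{(n)}_{k^4}\bigr)^kE_k.$$
This is again a scale, by Fact \ref{fact} and Lemma \ref{gamma}. The right side depends monotonically on the scale $(M_l^{(n)})_l$, so $M_l^{(n)}$ increases with $n$. The norms $M_l=\sup_nM_l^{(n)}$ form a scale.

Suppose symmetric norms $\nu_n$ increase pointwise to $\nu$. For fixed $x$ and $\ii$, the vectors $T^{(n)}_{r,\ii}x$ increase to $T_{r,\ii}x$ and converge to it in $\ell_1$. Hence $\nu_n(T^{(n)}_{r,\ii}x)$ increases to $\nu(T_{r,\ii}x)$, and so $\Gamma_r^{(n)}\nu_n$ increases to $\Gamma_r\nu$. Applying this $k$ times shows that $(\Gamma^{(n)}_{k^4})^kE_k$ increases to $\Gamma_{k^4}^{\,k}E_k$, which gives \eqref{implicit}.
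\end{proof}

We fix this scale for the remainder of the paper. Note that $E_k\leqslant N_k\leqslant M_k$, and that $\Gamma_r^dE_k$ is $k^2$-convex whenever $r\geqslant k$ and $d\geqslant0$. The following lemma allows us to increase the index $r$ by removing the first few sets of a system.

\begin{lemma}\label{peel}
If $\nu$ is a $q$-convex symmetric norm and $r\leqslant r'$, then
\begin{enumerate}[(i)]
\item $\Gamma_r\nu\leqslant(r'+1)^{1/q}\max\{M_r,\Gamma_{r'}\nu\}$,
\item $\Gamma_r\nu\leqslant r'\|\cdot\|_\infty+2^{1/q}\max\{M_r,\Gamma_{r'}\nu\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$ and $\ii=(I_1,\ldots,I_m)$, and let $y=T_{r,\ii}x$. Let $j_0\leqslant m$ be the largest index with $\sum_{i<j_0}|I_i|<r'$. Then $j_0\leqslant r'$, and
$$\sum_{j<j_0}y(j)\leqslant\sum_{j<j_0}\|I_jx\|_1\leqslant r'\|x\|_\infty.$$
Every coordinate of $y$ is at most $M_r(x)$. For $j_0<j\leqslant m$, we have $l_j\geqslant r'+\sum_{j_0<i<j}|I_i|$. Comparison with the system $(I_{j_0+1},\ldots,I_m)$ therefore gives
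$$\nu\Bigl(\sum_{j>j_0}y(j)e_j\Bigr)\leqslant\Gamma_{r'}\nu(x).$$
For $(i)$, split $y$ into its first $j_0$ coordinates, taken separately, and this tail, and apply Fact \ref{fact}$(iii)$. For $(ii)$, estimate the coordinates before $j_0$ in $\ell_1$, and apply the same fact to the coordinate $j_0$ and the tail.
\end{proof}

\section{Estimates for disjoint sequences}

We now prove the three facts described in the introduction. For the first two, we fix a bound $n$ on the size of the supports and use downward induction on the index of the norm.

For $C\geqslant1$, we say a symmetric norm $\nu$ is $(C,n)$-\emph{dominant} if
$$\nu\Bigl(\sum_i a_ix_i\Bigr)\leqslant C\nu(a)\max_i\nu(x_i)$$
whenever $x_1,\ldots,x_m$ are disjoint, $a=\sum_{i=1}^m a_ie_i$, and $\sum_i a_ix_i\in c_{00}^n$. A supremum of $(C,n)$-dominant norms is $(C,n)$-dominant.

\begin{lemma}\label{dominant}
Suppose $\nu$ is a $q$-convex, $(C,n)$-dominant symmetric norm, and that $M_l$ is $(C,n)$-dominant for every $l\geqslant r$. Then $\Gamma_r\nu$ is $(2^{1/q}r^{1/r^2}C,n)$-dominant.
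\end{lemma}

\begin{proof}
Let $x=\sum_i a_ix_i\in c_{00}^n$, where the $x_i$ are disjoint and $\Gamma_r\nu(x_i)\leqslant1$. Fix a system $\ii=(I_1,\ldots,I_m)$, with $l_j$ as in \eqref{step}. Let $J_j$ be the set of those $i$ such that $\supp(x_i)$ meets $I_j$ but none of $I_1,\ldots,I_{j-1}$, and let $O_j=J_1\cup\ldots\cup J_{j-1}$. The sets $J_j$ are pairwise disjoint, $|J_j|\leqslant|I_j|$, and $|O_j|\leqslant l_j-r<l_j$. We have
$$I_jx=w_j+\sum_{i\in O_j}a_iI_jx_i,\qquad\text{where}\qquad w_j=\sum_{i\in J_j}a_iI_jx_i.$$
This expresses $I_jx$ as a sum of at most $l_j$ disjoint vectors. For each $j$, select one of these vectors having the largest $M_{l_j}$ norm. Let $G$ be the set of $j$ for which $w_j$ is selected. For $j\notin G$, let $i(j)\in O_j$ be the index of the selected vector. Since $l^{1/l^2}$ decreases for $l\geqslant2$, Fact \ref{fact}$(iii)$ gives
$$T_{r,\ii}x\leqslant r^{1/r^2}(u+v),$$
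where $u$ and $v$ are the disjoint vectors
$$u=\sum_{j\notin G}|a_{i(j)}|M_{l_j}(I_jx_{i(j)})e_j,\qquad v=\sum_{j\in G}M_{l_j}(w_j)e_j.$$

We first estimate $u$. Write $u=\sum_i|a_i|y_i$, where
$$y_i=\sum_{j\notin G,\ i(j)=i}M_{l_j}(I_jx_i)e_j.$$
The $y_i$ are disjoint and $0\leqslant y_i\leqslant T_{r,\ii}x_i$, so $\nu(y_i)\leqslant1$. Also $u\in c_{00}^n$, since $u\leqslant T_{r,\ii}x$. Therefore $\nu(u)\leqslant C\nu(a)\leqslant C\,\Gamma_r\nu(a)$.

Next, $M_{l_j}(I_jx_i)\leqslant M_r(x_i)\leqslant\Gamma_r\nu(x_i)\leqslant1$, so dominance of $M_{l_j}$ gives $M_{l_j}(w_j)\leqslant CM_{l_j}(J_ja)$. The non-empty sets $J_j$ form a system, and $l_j\geqslant r+\sum_{i<j}|J_i|$. It follows that $\nu(v)\leqslant C\,\Gamma_r\nu(a)$.

By $q$-convexity of $\nu$, we conclude that $\nu(T_{r,\ii}x)\leqslant2^{1/q}r^{1/r^2}C\,\Gamma_r\nu(a)$.
\end{proof}

\begin{proposition}\label{upper}
For every $r$, all disjoint $x_1,\ldots,x_m$, and all $a=\sum_{i=1}^m a_ie_i$,
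$$M_r\Bigl(\sum_{i=1}^m a_ix_i\Bigr)\leqslant e^{2/r}M_r(a)\max_iM_r(x_i).$$
\end{proposition}

\begin{proof}
Fix $n$. We show that $M_r$ is $(e^{2/r},n)$-dominant for all $r$. Since $M_r\leqslant n^{1/r^2}\|\cdot\|_\infty$ on $c_{00}^n$, this is true for all sufficiently large $r$.

Assume it is true for every index greater than $r$. Fix $k\geqslant r$ and let $s=k^4>r$. Then $M_l$ is $(e^{2/s},n)$-dominant for every $l\geqslant s$, and so is $E_k$ by Lemma \ref{base}$(i)$. Since $2^{1/k^2}s^{1/s^2}\leqslant e^{1/k^2}$, applying Lemma \ref{dominant} $k$ times shows that $N_k=\Gamma_s^kE_k$ is $(e^{1/k+2/s},n)$-dominant. As $1/k+2/k^4\leqslant2/r$, we finish by taking the supremum over $k\geqslant r$.
\end{proof}

The next proposition is the source of the lower estimates. Although $N_k$ contains only $k$ applications of $\Gamma_{k^4}$, a further application is controlled by $N_{k+1}$ and $M_r$.

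\begin{proposition}\label{lower}
For every $r$, $\Gamma_rM_r\leqslant e^{2/\sqrt r}M_r$.
\end{proposition}

\begin{proof}
Fix $n$. All inequalities in this proof are understood to hold on $c_{00}^n$. The norm $\Gamma_rM_r$ is $r^2$-convex, so $\Gamma_rM_r\leqslant n^{1/r^2}\|\cdot\|_\infty\leqslant n^{1/r^2}M_r$. Thus the claim holds for all sufficiently large $r$.

Assume it holds for every index greater than $r$. Fix $k\geqslant r$ and let
$$s=k^4,\qquad s'=(k+1)^4,\qquad\Lambda=e^{2/k^2},\qquad\gamma=(s'+1)^{1/k^2},\qquad F_d=\Gamma_{s'}^dE_k.$$
The inductive hypothesis gives $\Gamma_{s'}M_s\leqslant\Gamma_sM_s\leqslant\Lambda M_s$. By \eqref{large}, both $\gamma^{k+1}$ and $\Lambda^{k+1}$ are at most $e^{1/\sqrt k}$.

We claim that for every $d\geqslant0$,
\begin{equation}\label{upgrade}
\Gamma_s^dE_k\leqslant\gamma^d\max\{F_d,\Lambda^dM_s\}.
\end{equation}
This is clear for $d=0$. Since $F_d$ is $k^2$-convex, Lemma \ref{peel}$(i)$ gives $\Gamma_sF_d\leqslant\gamma\max\{M_s,F_{d+1}\}$. If \eqref{upgrade} holds for $d$, then by Lemma \ref{gamma}$(iii)$,
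$$\Gamma_s^{d+1}E_k\leqslant\gamma^d\max\{\Gamma_sF_d,\Lambda^d\Gamma_sM_s\}\leqslant\gamma^{d+1}\max\{F_{d+1},\Lambda^{d+1}M_s\}.$$
This proves the claim.

By Lemma \ref{base}$(ii)$ and Lemma \ref{gamma}$(iii)$,
$$F_{k+1}\leqslant e^{1/\sqrt k}\,\Gamma_{s'}^{k+1}E_{k+1}=e^{1/\sqrt k}N_{k+1}\leqslant e^{1/\sqrt k}M_r.$$
Applying $\Gamma_{s'}$ to \eqref{upgrade} with $d=k$, and using $M_s\leqslant M_r$, we obtain
$$\Gamma_{s'}N_k\leqslant\gamma^k\max\{F_{k+1},\Lambda^{k+1}M_s\}\leqslant\gamma^ke^{1/\sqrt k}M_r.$$
Finally, $N_k$ is $k^2$-convex, so Lemma \ref{peel}$(i)$ yields
$$\Gamma_rN_k\leqslant\gamma\max\{M_r,\Gamma_{s'}N_k\}\leqslant\gamma^{k+1}e^{1/\sqrt k}M_r\leqslant e^{2/\sqrt r}M_r.$$
Since $\Gamma_rM_r\leqslant\sup_{k\geqslant r}\Gamma_rN_k$, this completes the induction.
\end{proof}

\begin{definition}
A sequence $(x_n)_{n=1}^\infty\subset c_{00}$ is \emph{evanescent} if $\lim_{l}\limsup_nM_l(x_n)=0$.
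\end{definition}

\begin{proposition}\label{null}
If $(x_n)_{n=1}^\infty$ is evanescent, then $\lim_nM_r(x_n)=0$ for every $r$.
\end{proposition}

\begin{proof}
We begin with two observations about an evanescent sequence $(x_n)_{n=1}^\infty$. First, $\|x_n\|_\infty\to0$, because $\|\cdot\|_\infty\leqslant M_l$ for all $l$. Second, suppose $r_n\to\infty$, $\ii_n$ are systems, and $y_n=T_{r_n,\ii_n}x_n$. For each $l$ and all $n$ with $r_n\geqslant l$, Proposition \ref{lower} gives
\begin{equation}\label{transfer}
M_l(y_n)\leqslant\Gamma_{r_n}M_l(x_n)\leqslant\Gamma_lM_l(x_n)\leqslant e^{2/\sqrt l}M_l(x_n).
\end{equation}
In particular, $(y_n)_{n=1}^\infty$ is also evanescent.

Fix $k$, and let $s=k^4$ and $\rho=e^{3/k^2}$. We prove by induction on $d\geqslant0$ that every evanescent sequence satisfies
\begin{equation}\label{depth}
\limsup_n\Gamma_s^dE_k(x_n)\leqslant\rho^d\limsup_nM_s(x_n).
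\end{equation}
For $d=0$, Lemma \ref{base}$(iii)$ shows that for every $l\geqslant k$,
$$\limsup_nE_k(x_n)\leqslant\limsup_nE_l(x_n)\leqslant\limsup_nM_l(x_n).$$
So the left side of \eqref{depth} is zero.

Assume \eqref{depth} holds for $d$, let $\nu=\Gamma_s^dE_k$, and let $(x_n)_{n=1}^\infty$ be evanescent. Choose integers $r_n\geqslant s$ tending to infinity so slowly that $r_n\|x_n\|_\infty\to0$. Choose systems $\ii_n$ such that $y_n=T_{r_n,\ii_n}x_n$ satisfies $\nu(y_n)\geqslant\Gamma_{r_n}\nu(x_n)-1/n$. The inductive hypothesis applied to $(y_n)_{n=1}^\infty$, together with \eqref{transfer} for $l=s$, gives
$$\limsup_n\Gamma_{r_n}\nu(x_n)\leqslant\rho^d\limsup_nM_s(y_n)\leqslant\rho^de^{2/k^2}\limsup_nM_s(x_n).$$
By Lemma \ref{peel}$(ii)$,
$$\Gamma_s\nu(x_n)\leqslant r_n\|x_n\|_\infty+2^{1/k^2}\max\{M_s(x_n),\Gamma_{r_n}\nu(x_n)\}.$$
Since $2^{1/k^2}e^{2/k^2}\leqslant\rho$, we obtain \eqref{depth} for $d+1$.

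Now fix an evanescent sequence and let $\beta_l=\limsup_nM_l(x_n)\in[0,\infty]$, so that $\beta_l$ decreases to $0$. Taking $d=k$ in \eqref{depth}, we find that
$$\limsup_nN_k(x_n)\leqslant e^{3/k}\beta_{k^4}\qquad\text{for all }k.$$
The norm $M_r$ is the maximum of the finitely many norms $N_r,\ldots,N_{r^4-1},M_{r^4}$. Hence $\beta_r\leqslant e^{3/r}\beta_{r^4}$ for every $r$. Iterating,
$$\beta_r\leqslant\exp\Bigl(3\sum_{i=0}^\infty r^{-4^i}\Bigr)\lim_l\beta_l=0.\qedhere$$
\end{proof}

\begin{corollary}\label{growth}
For every $r$, the function $\lambda(n)=M_r(\one_n)$ satisfies $\lambda(n)\to\infty$ and $\log\lambda(n)/\log n\to0$.
\end{corollary}

\begin{proof}
By Lemma \ref{base}$(iv)$, $\lambda(n)\geqslant g_r(n)\to\infty$. Suppose $\alpha>0$ and $\lambda(n_i)\geqslant n_i^\alpha$ for some $n_i\to\infty$. Let $x_i=\one_{n_i}/\lambda(n_i)$. Whenever $l^2>1/\alpha$,
$$M_l(x_i)\leqslant n_i^{1/l^2-\alpha}\to0.$$
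So $(x_i)_{i=1}^\infty$ is evanescent. But $M_r(x_i)=1$ for all $i$, contradicting Proposition \ref{null}.
\end{proof}

\section{The spaces $X_p$}\label{spaces}

Fix $1<p\leqslant\infty$, let $p'$ be the conjugate exponent, and fix $r\geqslant k_0$ with $r^2>p'$. For $l\geqslant r$ and $z\in c_{00}$, let
$$\|z\|_{(l)}=\inf\{M_l(u)\|v\|_p:u,v\in c_{00},\ |z|\leqslant|uv|\}.$$
In this infimum we may assume that $u$ and $v$ are non-negative and supported in $\supp(z)$. When $p=\infty$, we have $\|\cdot\|_{(l)}=M_l$.

Each $\|\cdot\|_{(l)}$ is a symmetric norm. Only the triangle inequality for $p<\infty$ requires comment. Suppose $|z_i|\leqslant u_iv_i$ and $t_i=M_l(u_i)\|v_i\|_p>0$ for $i=1,2$. After rescaling, we may assume $M_l(u_i)^{p'}=\|v_i\|_p^p=t_i$. Then
$$|z_1+z_2|\leqslant(u_1^{p'}+u_2^{p'})^{1/p'}(v_1^p+v_2^p)^{1/p},$$
and $p'$-convexity of $M_l$ gives $\|z_1+z_2\|_{(l)}\leqslant t_1+t_2$.

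We let $X_p$ be the completion of $c_{00}$ with respect to $\|\cdot\|=\|\cdot\|_{(r)}$. The unit vectors form a normalized, $1$-symmetric basis of $X_p$. We first transfer the results of the previous section.

\begin{lemma}\label{product}
\begin{enumerate}[(i)]
\item If $z_1,\ldots,z_m\in c_{00}$ are disjoint and $a=\sum_{i=1}^m a_ie_i$, then $$\Bigl\|\sum_{i=1}^m a_iz_i\Bigr\|\leqslant e^{2/r}\|a\|\max_i\|z_i\|.$$
\item If $(I_1,\ldots,I_m)$ is a system and $l_j$ is as in \eqref{step}, then for all $z\in c_{00}$,
$$\Bigl\|\sum_{j=1}^m\|I_jz\|_{(l_j)}e_j\Bigr\|\leqslant e^{2/\sqrt r}\|z\|.$$
\item If $(z_n)_{n=1}^\infty\subset c_{00}$ and $\lim_l\limsup_n\|z_n\|_{(l)}=0$, then $\lim_n\|z_n\|=0$.
\item $\|\one_n\|=n^{1/p}M_r(\one_n)$ for all $n\in\nn$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Suppose $\|z_i\|<1$ for all $i$. Write $|z_i|\leqslant u_iv_i$, with $u_i,v_i\geqslant0$ supported in $\supp(z_i)$, $M_r(u_i)\leqslant1$, and $\|v_i\|_p\leqslant1$. If $|a|\leqslant bc$ with $b,c\geqslant0$, then
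$$\Bigl|\sum_i a_iz_i\Bigr|\leqslant\Bigl(\sum_i b(i)u_i\Bigr)\Bigl(\sum_i c(i)v_i\Bigr).$$
The first factor has $M_r$ norm at most $e^{2/r}M_r(b)$ by Proposition \ref{upper}. The second has $\ell_p$ norm at most $\|c\|_p$.

$(ii)$ If $|z|\leqslant|uv|$, then $\|I_jz\|_{(l_j)}\leqslant M_{l_j}(I_ju)\|I_jv\|_p$. So the vector on the left is dominated by the product of $T_{r,\ii}u$ and $\sum_j\|I_jv\|_pe_j$, where $\ii=(I_1,\ldots,I_m)$. The first factor has $M_r$ norm at most $e^{2/\sqrt r}M_r(u)$ by Proposition \ref{lower}. The second has $\ell_p$ norm at most $\|v\|_p$.

$(iii)$ Choose $r\leqslant k_1<k_2<\ldots$ and $n_1<n_2<\ldots$ such that $\|z_n\|_{(k_i)}<4^{-i}$ for all $n\geqslant n_i$. For $n\geqslant n_i$, choose $u_{n,i},v_{n,i}\geqslant0$ with
$$|z_n|\leqslant u_{n,i}v_{n,i},\qquad M_{k_i}(u_{n,i})\leqslant4^{-i},\qquad\|v_{n,i}\|_p\leqslant1.$$
For $n\geqslant n_1$, let $v_n=\sum_{i:n_i\leqslant n}2^{-i}v_{n,i}$. Let $u_n=|z_n|/v_n$ on $\supp(z_n)$, and $u_n=0$ elsewhere. Then $\|v_n\|_p\leqslant1$. For $n\geqslant n_i$ we have $u_n\leqslant2^iu_{n,i}$, and so $M_{k_i}(u_n)\leqslant2^{-i}$. Thus $(u_n)$ is evanescent, and $\|z_n\|\leqslant M_r(u_n)\to0$ by Proposition \ref{null}.

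$(iv)$ The upper estimate follows by taking $u=v=\one_n$. Conversely, suppose $|uv|\geqslant\one_n$. By Fact \ref{fact}$(iv)$ and the inequality between the arithmetic and geometric means,
$$M_r(u)\|v\|_p\geqslant M_r(\one_n)\Bigl(\prod_{i=1}^n|u(i)|\Bigr)^{1/n}n^{1/p}\Bigl(\prod_{i=1}^n|v(i)|\Bigr)^{1/n}\geqslant n^{1/p}M_r(\one_n).\qedhere$$
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
$(i)$ Let $(z_n)_{n=1}^\infty$ be a normalized block sequence. The numbers $\limsup_n\|z_n\|_{(l)}$ decrease with $l$. By Lemma \ref{product}$(iii)$, there exists $c>0$ such that all of them exceed $c$. We may therefore choose $n_1<n_2<\ldots$ recursively, with $n_1$ as large as we wish, so that
$$\|z_{n_j}\|_{(l_j)}>c,\qquad\text{where}\qquad I_j=\supp(z_{n_j})\quad\text{and}\quad l_j=r+\sum_{i<j}|I_i|.$$
By the Hahn--Banach theorem, there are linear functionals $f_j$ on $c_{00}$ with $f_j(z_{n_j})=1$ and $|f_j(z)|\leqslant c^{-1}\|I_jz\|_{(l_j)}$ for all $z$. Define
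$$Qa=\sum_ja(j)z_{n_j}\qquad\text{and}\qquad Rz=\sum_jf_j(z)e_j.$$
By Lemma \ref{product}$(i)$ and $(ii)$, these extend to operators on $X_p$ with $\|Q\|\leqslant e^{2/r}$ and $\|R\|\leqslant c^{-1}e^{2/\sqrt r}$. Clearly $RQ$ is the identity. Hence $(z_{n_j})_{j=1}^\infty$ is equivalent to $(e_j)_{j=1}^\infty$, and $QR$ is a projection onto its closed span.

Now let $(x_n)_{n=1}^\infty$ be normalized and weakly null. After passing to a subsequence, there is a normalized block sequence $(z_n)_{n=1}^\infty$ with $\|x_n-z_n\|\leqslant2^{-n}$. Make the selection above with $n_1$ so large that $2^{1-n_1}c^{-1}e^{2/\sqrt r}<1$. The formula $Q'e_j=x_{n_j}$ defines an operator with $\|Q'-Q\|\leqslant2^{1-n_1}$, so $RQ'$ is invertible. Then $(RQ')^{-1}R$ is a left inverse for $Q'$, and the conclusion follows as before.

$(ii)$ Combine Lemma \ref{product}$(iv)$ with Corollary \ref{growth}.

$(iii)$ By $(ii)$, the basis of $X_p$ is not equivalent to that of $c_0$ or of any $\ell_q$. By $(i)$, no normalized block sequence is equivalent to the basis of $c_0$ or $\ell_1$. The basis of $X_p$ is unconditional, so $X_p$ is reflexive by James's theorem \cite[Section 1.c]{LT1}. In particular, it contains neither $c_0$ nor $\ell_1$. For $1<q<\infty$, the $\ell_q$ basis is weakly null, so $(i)$ also excludes $\ell_q$.

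$(iv)$ Let $p<\infty$, and define $w>1$ by $1/w=1/p+1/r^2$. Let $z=\sum_iz_i$ be a sum of disjoint, non-zero vectors, and let $A_i=\supp(z_i)$. If $|z|\leqslant|uv|$, then $\|z_i\|\leqslant M_r(u)\|A_iv\|_p$. Hence $(\sum_i\|z_i\|^p)^{1/p}\leqslant\|z\|$.

In the other direction, suppose $|z_i|\leqslant u_iv_i$ with $u_i,v_i\geqslant0$ supported in $A_i$, and let $t_i=M_r(u_i)\|v_i\|_p$. Rescale so that $M_r(u_i)=t_i^{w/r^2}$ and $\|v_i\|_p=t_i^{w/p}$. By $r^2$-convexity of $M_r$,
$$\|z\|\leqslant M_r\Bigl(\sum_iu_i\Bigr)\Bigl\|\sum_iv_i\Bigr\|_p\leqslant\Bigl(\sum_it_i^w\Bigr)^{1/w}.$$
Thus the Banach lattice $X_p$ satisfies an upper $w$-estimate with $w>1$ and a lower $p$-estimate with $p<\infty$. Every such lattice has an equivalent uniformly convex norm \cite[Section 1.f]{LT2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spreading}]
Theorem \ref{main}$(i)$ gives $(\omega_1,U)$-homogeneity, which implies $(\xi,U)$-homogeneity for every $\xi$. Suppose a normalized basic sequence in $X_p$ generates a spreading model. The sequence is weakly null by reflexivity, so it has a subsequence equivalent to $U$. This subsequence generates the same spreading model. Since $U$ is $1$-symmetric, the spreading model is equivalent to $U$. It is not classical, by Theorem \ref{main}$(iii)$.
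\end{proof}

\begin{proof}[Proof of Theorem \ref{ideals}]
$(i)$ Let $A:X_p\to X_p$ be non-compact. By reflexivity, there is a normalized, weakly null sequence $(x_n)_{n=1}^\infty$ with $\inf_n\|Ax_n\|>0$. Apply Theorem \ref{main}$(i)$ first to $(x_n)$, and then to the normalized images of the resulting subsequence. Since the basis is symmetric, we obtain a subsequence such that both $(x_{n_j})$ and $(Ax_{n_j})$ are equivalent to $(e_j)$, and $(Ax_{n_j})$ spans a complemented subspace. So there are operators $B,D$ on $X_p$ with $Be_j=x_{n_j}$ and $DAx_{n_j}=e_j$ for all $j$. Then $DAB$ is the identity.

It follows that every proper ideal consists of compact operators. On the other hand, a non-zero closed ideal contains the finite rank operators. Since $X_p$ has a basis, it then contains all compact operators.

$(ii)$ Every closed, infinite dimensional subspace of $X_p$ contains a normalized, weakly null sequence, to which Theorem \ref{main}$(i)$ applies.

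$(iii)$ If $X_{p_1}$ and $X_{p_2}$ had isomorphic infinite dimensional subspaces, then two applications of Theorem \ref{main}$(i)$ would show that their bases are equivalent. By Theorem \ref{main}$(ii)$, this forces $p_1=p_2$.
\end{proof}

\begin{rem}
The upper equivalence constant for block sequences in Theorem \ref{main}$(i)$ is uniform. The lower constant is not, in agreement with \cite{FPR}. Indeed, a uniform lower constant $c$, applied to successive copies of $\one_n/\|\one_n\|$, would give $\lambda(mn)\geqslant c\lambda(m)\lambda(n)$ for all $m,n$. Fixing $m$ with $c\lambda(m)>1$ and iterating would contradict Theorem \ref{main}$(ii)$.
\end{rem}

\section{A remark on the exponent $p=1$}

The model underlying the $\xi$-Schur spaces is rigid: there is no analogue of $X_p$ for $p=1$. This rigidity is essentially known, and the summation argument below is of the kind used in \cite{AOST}. We include it to complete the following statement.

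\begin{corollary}
Let $1\leqslant p\leqslant\infty$. There exists a $1$-symmetric Rosenthal basis $(u_i)_{i=1}^\infty$, not equivalent to the basis of $c_0$ or any $\ell_q$, with $\|\sum_{i=1}^nu_i\|=n^{1/p+o(1)}$ if and only if $p>1$.
\end{corollary}

\begin{proof}
For $p>1$, take the basis of $X_p$.

Let $(u_i)_{i=1}^\infty$ be any $1$-symmetric Rosenthal basis, and let $\varphi(n)=\|\sum_{i=1}^nu_i\|$. We claim that there exists $C$ with $\varphi(mn)\leqslant C\varphi(m)\varphi(n)$ for all $m,n$. If not, choose $m_k,n_k$ for each $k\in\nn$ with $\varphi(m_kn_k)\geqslant4^k\varphi(m_k)\varphi(n_k)$. Form successive blocks
$$y_j=\sum_{k=1}^j2^{-k}y_{j,k},$$
where the $y_{j,k}$ are disjoint and each $y_{j,k}$ is a sum of $n_k$ basis vectors divided by $\varphi(n_k)$. Then $1/2\leqslant\|y_j\|\leqslant1$. For any set $F\subset\{k,k+1,\ldots\}$ with $|F|=m_k$,
$$\Bigl\|\sum_{j\in F}y_j\Bigr\|\geqslant2^{-k}\frac{\varphi(m_kn_k)}{\varphi(n_k)}\geqslant2^k\varphi(m_k).$$
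So no subsequence of $(y_j/\|y_j\|)_{j=1}^\infty$ is equivalent to $(u_i)_{i=1}^\infty$. This contradiction proves the claim.

It follows that $\varphi(n^j)\leqslant(C\varphi(n))^j$ for all $n,j$. If $\varphi(n)=n^{1+o(1)}$, then taking $j^{\text{th}}$ roots and letting $j\to\infty$ gives $\varphi(n)\geqslant n/C$ for all $n$. By Fact \ref{fact}$(iv)$, $(u_i)_{i=1}^\infty$ is then equivalent to the $\ell_1$ basis.
\end{proof}

\end{document}
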